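\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\DTV}{\mathrm{D}_{\mathrm{TV}}}
\newcommand{\ZHC}{Z_{\mathrm{HC}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\NP}{\textnormal{\textbf{NP}}}
\newcommand{\RP}{\textnormal{\textbf{RP}}}

\title{Approximately counting independent sets in planar graphs}
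\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a fully polynomial-time randomised approximation scheme (FPRAS) for the hard-core partition function on all planar graphs at every fugacity $\lambda\le 1$.
In particular, the number of independent sets of a planar graph can be approximated in polynomial time.
The previous range, due to Guo and Zhang, was $\lambda<1/1443$.
Our algorithm extends to 2-spin systems, and completes their classification on planar graphs in the absence of an external field.
The main ingredient is a separator theorem for site percolation with parameter $1/2$ on an arbitrary planar graph.
\end{abstract}

\maketitle

\section{Introduction}

The hard-core model is a probability distribution on the family $\mathcal I(G)$ of independent sets of a graph $G=(V,E)$.
At fugacity $\lambda>0$, a set $I$ has weight $\lambda^{|I|}$, and the total weight is the partition function
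\[
  \ZHC(G,\lambda):=\sum_{I\in\mathcal I(G)}\lambda^{|I|}.
\]
The case $\lambda=1$ is the problem of counting independent sets.
On graphs of maximum degree $\Delta\ge3$, approximating $\ZHC$ is tractable below the tree uniqueness threshold $\lambda_c(\Delta)\sim e/\Delta$ \cite{Wei06} and \NP-hard above it \cite{SS14,GSV16}.
For $\lambda=1$, the tractable degrees are $\Delta\le5$.

Much less is known when the degree bound is replaced by planarity.
Goldberg, Jerrum, and McQuillan \cite{GJM15} proved \NP-hardness for $\lambda>312$.
Earlier algorithms for planar graphs needed either $\lambda=O(1/\sqrt\Delta)$ \cite{Hay06} or strong spatial mixing \cite{YZ13,Che24}, and at any fixed fugacity the latter fails on trees of large degree.
Recently, Guo and Zhang \cite{GZ26} obtained the first algorithm for all planar graphs at a constant fugacity, namely for $\lambda<1/1443$.
To our knowledge, this range has not been improved since.

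Our main result extends it up to and including the unweighted case.

\begin{theorem}\label{thm:HC}
Fix $0<\lambda\le1$.
There is a randomised algorithm which, given an $n$-vertex planar graph $G$ and $\eps>0$, runs in time $\mathrm{poly}(n,1/\eps)$ and with probability at least $3/4$ returns $\ZHC(G,\lambda)$ to within a factor $e^{\pm\eps}$.
\end{theorem}

In other words, there is a fully polynomial-time randomised approximation scheme (FPRAS) for the number of independent sets in planar graphs.
The underlying sampler is single-site Glauber dynamics, whose spectral gap we show to be at least $n^{-C}$ for an absolute constant $C$.
The constant that our proof gives is enormous, and we have made no attempt to reduce it.
We leave the range $1<\lambda\le312$ open.

The proof uses just one feature of the model: changing the spins around a vertex moves its conditional distribution by at most $1/2$ in total variation distance.
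Theorem~\ref{thm:gap} gives the same spectral gap bound for every planar spin system with this feature.
As an application, consider the 2-spin partition function
\[
  Z_{(\beta,\gamma,\lambda)}(G):=\sum_{\sigma\in\{0,1\}^V}\beta^{m_0(\sigma)}\gamma^{m_1(\sigma)}\lambda^{|\sigma^{-1}(1)|},
\]
where $m_i(\sigma)$ counts the edges with both ends at spin $i$.
The two spins can be named so that $\beta\ge\gamma$.
Throughout, parameters of counting problems are fixed and efficiently computable.

\begin{theorem}\label{thm:2-spin}
If $\beta\ge1$, $0\le\gamma\le\beta$, and $0<\lambda\le1$, then $Z_{(\beta,\gamma,\lambda)}$ has an FPRAS on planar graphs.
\end{theorem}

Guo and Zhang \cite[Theorem 3]{GZ26} proved this for $\lambda<1/1443$.
They also proved hardness whenever $0<\beta<1$, except for the zero-field Ising model ($\beta=\gamma$ and $\lambda=1$), which is exactly solvable.
The two results together settle every $\lambda\le1$.
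In particular, if $\NP\ne\RP$, then a 2-spin system with no external field has an FPRAS on planar graphs exactly when $\max\{\beta,\gamma\}\ge1$ or $\beta=\gamma$.

Both theorems rest on a statement about percolation, which is our main technical contribution.
Declare each vertex of a graph \emph{open} or \emph{closed}, independently and with probability $1/2$ each.
A path is open (or closed) if all its vertices are.

\begin{theorem}\label{thm:separator}
There are absolute constants $c>0$ and $n_0$ with the following property.
Every planar graph with $n\ge n_0$ vertices has disjoint vertex sets $V_1$ and $V_2$, each of size at least $n/8$, such that with probability at least $c$, no open path joins a neighbour of $V_1$ to a vertex of $V_2$.
\end{theorem}

The sets $V_1$ and $V_2$ are deterministic, which is what the application requires.
For a box in the triangular lattice, Theorem~\ref{thm:separator} follows from Russo--Seymour--Welsh estimates.
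Proofs of such estimates use symmetries of the lattice (see \cite{KT23}), whereas our graph need not have any.
The closest results we know of concern infinite planar graphs.
Peled \cite{Pel20} bounded the percolation threshold away from zero for a large class of them.
Glazman, Harel, and Zelesko \cite{GHZ25} showed that at parameter $1/2$, every locally finite planar graph has either no infinite cluster or infinitely many.

Finally, since the exponent in Theorem~\ref{thm:HC} is so large, we give a separate short argument for a spectral gap of optimal order at smaller fugacities.
It needs only sparsity.

\begin{theorem}\label{thm:sparse}
Let $G$ be an $n$-vertex graph that has an orientation with all out-degrees at most $d$, where $d\ge1$.
If $\lambda<1/(8d-1)$, then the Glauber dynamics $P$ for the hard-core model on $G$ satisfies
\[
  \gap(P)\ge\frac1n\left(1-\sqrt{\frac{8d\lambda}{1+\lambda}}\right).
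\]
\end{theorem}

Planar graphs have arboricity at most $3$, so we may take $d=3$.
This gives mixing time $O(n^2)$ for every fixed $\lambda<1/23$.
It also extends the bound $\gap(P)\ge1/(2n)$ of \cite{GZ26} from $\lambda\le1/1443$ to $\lambda\le1/95$.
The order $1/d$ is best possible unless $\NP=\RP$, because every graph of maximum degree $2d$ has such an orientation.

\subsection{Technical overview}

The passage from Theorem~\ref{thm:separator} to rapid mixing uses known ideas.
By disagreement percolation \cite{BM94,BS94}, the spins on $V_1$ and the spins on $V_2$ have correlation bounded away from $1$.
Hence, at the cost of a constant factor in the spectral gap, we may pin one of these two sets.
What remains is a planar system with at most $7n/8$ vertices, and $O(\log n)$ rounds cost a polynomial factor.
Lubetzky and Sly \cite{LS12} used a recursion of this kind for the critical Ising model on the square lattice, and Chen \cite{Che24} developed such recursions for graphs with good separators.
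See Section~\ref{sec:FPRAS}.

The new work is in Section~\ref{sec:percolation}.
We measure how strongly two sets are connected by the negative logarithm of the probability that no open path joins them.
The central step is Proposition~\ref{prop:midline}.
It says that if the left and right sides of a triangulated quadrilateral are connected with bounded strength, then some deterministic path from top to bottom has bounded strength to both of them.
We assemble this path from \emph{bridges}, which are connected sets whose strength to each of the two sides is a large constant.
By the Hex theorem, the bridges cover a path from top to bottom.
Two strongly connected bridges can be joined at bounded cost (Lemma~\ref{lem:join}), and a family of disjoint, pairwise weakly connected bridges has bounded size (Lemma~\ref{lem:packing}).
So boundedly many bridges suffice.

Both lemmas divide a boundary into arcs and then ask for open and closed paths from alternate arcs.
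We take this device from \cite{GHZ25}; it goes back to Zhang's argument for the square lattice (see \cite{Gri99}).
It relies on the symmetry between open and closed vertices at parameter $1/2$, which corresponds exactly to $\lambda=1$.
To get from quadrilaterals to a balanced separator, we grow a clique minor in the manner of Alon, Seymour, and Thomas \cite{AST90}, with strength taking the role of cardinality.

Theorem~\ref{thm:sparse} is proved in Section~\ref{sec:sparse} by expanding the square of the generator.
This is the Bochner method \cite{BCDP06}, which has recently been applied to spin systems in \cite{GJMPPS26,GZ26,CL26}, among others.
We use the nonnegative terms from nonadjacent pairs of vertices to pay for large in-degrees.

\section{FPRAS up to fugacity one}\label{sec:FPRAS}

In this section we deduce Theorems~\ref{thm:HC} and~\ref{thm:2-spin} from Theorem~\ref{thm:separator}.

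\subsection{Spin system preliminaries}

A \emph{spin system} on $G=(V,E)$ with a finite spin set $\Sigma$ is a distribution
\[
  \mu(\sigma)\propto\prod_{v\in V}h_v(\sigma_v)\prod_{uv\in E}a_{uv}(\sigma_u,\sigma_v),\qquad\sigma\in\Sigma^V,
\]
where all the factors are nonnegative.
We write $X$ for a sample from $\mu$.
A \emph{pinning} on $S\subseteq V$ is an element $\tau\in\Sigma^S$ with $\Pr(X_S=\tau)>0$.
The conditional distribution $\mu^\tau$ of the other spins is a spin system on $G[V\setminus S]$, and $\mu^\tau_U$ denotes its marginal on $U$.
It depends only on the values of $\tau$ at vertices with a neighbour outside $S$.

Functions are defined on the support of $\mu$, and inner products and norms are those of $L^2(\mu)$.
Let $P_vf:=\Ex[f\mid X_{V\setminus\{v\}}]$, which is an orthogonal projection.
With $n=|V|$, Glauber dynamics is the Markov chain $P:=\frac1n\sum_vP_v$.
Its spectral gap is
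\begin{equation}\label{eq:gap}
  \gap(P)=\inf_{f:\,\Var(f)>0}\frac{\mathcal E(f)}{n\Var(f)},
  \qquad\text{where}\quad
  \mathcal E(f):=\sum_{v\in V}\|f-P_vf\|^2.
\end{equation}
Let $\mu_{\min}$ be the least positive value of $\mu$.
As $P$ is positive semidefinite, the chain is within total variation distance $\eps$ of $\mu$ after
\begin{equation}\label{eq:mixing}
  O\left(\frac1{\gap(P)}\log\frac1{\eps\mu_{\min}}\right)
\end{equation}
steps, from any initial state in the support \cite{LP17}.

\subsection{Factorising the variance over two blocks}

We work under the following assumption.

\begin{condition}\label{cond:half}
For every vertex $v$ and all pinnings $\tau,\tau'$ on $V\setminus\{v\}$, we have $\DTV(\mu_v^\tau,\mu_v^{\tau'})\le1/2$.
\end{condition}

By convexity, the same bound then holds for pinnings on any subset of $V\setminus\{v\}$.
Moreover, every $\mu^\tau$ inherits Condition~\ref{cond:half} from $\mu$.
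The next lemma is the coupling of van den Berg and Maes \cite{BM94}, and we include the short proof.

\begin{lemma}\label{lem:disagreement}
Suppose that $\mu$ satisfies Condition~\ref{cond:half}.
Let $V_1,V_2$ be disjoint sets such that, with probability at least $c$, no open path joins a neighbour of $V_1$ to $V_2$.
Then
\begin{equation}\label{eq:overlap}
  \DTV(\mu^\tau_{V_2},\mu^{\tau'}_{V_2})\le1-c
  \qquad\text{for all pinnings $\tau,\tau'$ on $V_1$.}
\end{equation}
\end{lemma}

\begin{proof}
We extend $\tau$ and $\tau'$ one vertex at a time.
Let $\sigma,\sigma'$ be the current pinnings.
If some unpinned vertex is adjacent to a vertex where they differ, let $v$ be the first such vertex in a fixed order.
By Condition~\ref{cond:half}, there are distributions $\nu_0,\nu,\nu'$ with $\mu_v^\sigma=(\nu_0+\nu)/2$ and $\mu_v^{\sigma'}=(\nu_0+\nu')/2$.
Now reveal whether $v$ is open.
If it is closed, give it the same spin in both copies, drawn from $\nu_0$.
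Otherwise draw its two spins from $\nu$ and $\nu'$.
Once there is no such vertex $v$, we have $\mu^\sigma=\mu^{\sigma'}$, and we complete both copies identically.

This is a coupling of $\mu^\tau$ and $\mu^{\tau'}$.
By induction, every vertex outside $V_1$ where the copies differ is joined to a neighbour of $V_1$ by an open path.
\end{proof}

The following two-block estimate is also standard.

\begin{lemma}\label{lem:two-block}
If \eqref{eq:overlap} holds with $c>0$, then every function $f$ satisfies
\[
  \Var(f)\le\frac2c\Big(\Ex[\Var(f\mid X_{V_1})]+\Ex[\Var(f\mid X_{V_2})]\Big).
\]
\end{lemma}

\begin{proof}
Let $\Pi_i:=\Ex[\,\cdot\mid X_{V_i}]$, acting on functions of mean zero, and let $\osc(g):=\max g-\min g$.
By \eqref{eq:overlap},
\[
  \osc(\Pi_1\Pi_2\Pi_1g)\le(1-c)\osc(\Pi_2\Pi_1g)\le(1-c)\osc(g).
\]
So every eigenvalue of $\Pi_1\Pi_2\Pi_1$ is at most $1-c$, and the operator norm of $\Pi_2\Pi_1$ is at most $\sqrt{1-c}\le1-c/2$.

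We may assume that $f$ has mean zero.
Put $s:=\|\Pi_1f\|^2+\|\Pi_2f\|^2$.
Then $2\langle\Pi_1f,\Pi_2f\rangle\le(1-c/2)s$, and hence
\[
  s^2=\langle f,\Pi_1f+\Pi_2f\rangle^2\le\|f\|^2(2-c/2)s.
\]
The two expected conditional variances add up to $2\|f\|^2-s$, which is therefore at least $(c/2)\|f\|^2$.
\end{proof}

\subsection{The algorithm}

We first bound the spectral gap.

\begin{theorem}\label{thm:gap}
There is an absolute constant $C$ such that $\gap(P)\ge n^{-C}$ for every spin system on an $n$-vertex planar graph that satisfies Condition~\ref{cond:half}.
\end{theorem}

\begin{proof}
Let $\alpha(n)\in[1,\infty]$ be the least constant such that $\Var(f)\le\alpha(n)\mathcal E(f)$ for all $f$ and all such systems with at most $n$ vertices.
Then $\alpha(1)=1$.
Consider a system with exactly $n\ge2$ vertices.
For a nonempty set $S\subsetneq V$, we apply the definition of $\alpha$ to each $\mu^\tau$, with $\tau$ a pinning on $S$, and average over $\tau$.
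This gives
\begin{equation}\label{eq:pinned}
  \Ex[\Var(f\mid X_S)]\le\alpha(n-|S|)\sum_{v\notin S}\|f-P_vf\|^2\le\alpha(n-|S|)\,\mathcal E(f).
\end{equation}

If $V_1$ and $V_2$ are distinct single vertices, then \eqref{eq:overlap} holds with constant $1/2$ by Condition~\ref{cond:half}.
Lemma~\ref{lem:two-block} and \eqref{eq:pinned} then give $\alpha(n)\le8\alpha(n-1)$, so $\alpha(n)\le8^n$.

For $n\ge n_0$, take instead the sets $V_1,V_2$ and the constant $c$ of Theorem~\ref{thm:separator}.
Lemmas~\ref{lem:disagreement} and~\ref{lem:two-block} and \eqref{eq:pinned} give
\[
  \alpha(n)\le\max\left\{\alpha(n-1),\ \frac4c\,\alpha(\lfloor7n/8\rfloor)\right\}.
\]
By induction, $\alpha(n)\le8^{n_0}n^{C'}$ for all $n$, where $(8/7)^{C'}=4/c$.
The theorem follows, because $\gap(P)\ge1/(n\alpha(n))$ by \eqref{eq:gap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HC}]
Identify an independent set with its indicator vector.
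Under any pinning, an unpinned vertex has spin $1$ with probability in $[0,\lambda/(1+\lambda)]\subseteq[0,1/2]$.
So Condition~\ref{cond:half} holds.
Enumerate the vertices as $v_1,\dots,v_n$.
Then
\[
  \frac1{\ZHC(G,\lambda)}=\mu(\mathbf 0)=\prod_{i=1}^n\Pr\big(X_{v_i}=0\mid X_{v_1}=\dots=X_{v_{i-1}}=0\big),
\]
and each factor is at least $1/2$.
Each of these $n$ conditional systems satisfies the hypotheses of Theorem~\ref{thm:gap} and has $\log(1/\mu_{\min})=O(n)$.
By \eqref{eq:mixing}, Glauber dynamics started from $\mathbf 0$ samples from it approximately in polynomial time.
Assuming $\eps\le1$, we use polynomially many samples to estimate each factor to within additive error $\eps/(8n)$, with failure probability at most $1/(4n)$.
The reciprocal of the product of the estimates is the required output.
\end{proof}

\subsection{Extension to 2-spin systems}

\begin{proof}[Proof of Theorem~\ref{thm:2-spin}]
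Suppose first that $\gamma\le1$.
If a vertex has $a$ neighbours at spin $0$ and $b$ neighbours at spin $1$, then the odds of its having spin $1$ are $\lambda\beta^{-a}\gamma^b\le1$.
The proof of Theorem~\ref{thm:HC} therefore applies, now with $\mu(\mathbf 0)=\beta^{|E|}/Z_{(\beta,\gamma,\lambda)}(G)$.
We still have $\log(1/\mu_{\min})=O(n)$, since $|E|\le3n$.

The remaining case $\beta\ge\gamma>1$ is known for all graphs \cite{JS93,GJP03}.
Up to the factor $(\beta/\gamma)^{|E|/2}$, the system is a ferromagnetic Ising model with edge weight $\sqrt{\beta\gamma}$ and fields $\lambda(\gamma/\beta)^{\deg(v)/2}$.
These fields are all at most $1$, and the cited works give an FPRAS in that situation.
\end{proof}

\section{Separators for planar percolation}\label{sec:percolation}

In this section we prove Theorem~\ref{thm:separator}.
A path may consist of a single vertex, and we identify paths and walks with their vertex sets when convenient.
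An \emph{$S$--$S'$ path} is any path that starts in $S$ and ends in $S'$.
A vertex set is \emph{connected} if it is nonempty and induces a connected subgraph.
Two disjoint sets are \emph{adjacent} if an edge joins them.

\subsection{Percolation preliminaries}

\begin{definition}[strength]
The \emph{strength} of a family $\cF$ of paths is
\[
  \kappa(\cF):=-\log_2\Pr(\text{no path in $\cF$ is open}).
\]
We write $\kappa_Q(S,S')$ for the strength of the family of all $S$--$S'$ paths in a graph $Q$, and omit $Q$ when it is clear.
\end{definition}

We use the following facts repeatedly.
The first follows from Harris's inequality \cite{Har60}, which says that decreasing events are positively correlated.
The other two are immediate.
\begin{itemize}
  \item[(K1)] If each path in $\cF$ contains a path in $\cF_1\cup\dots\cup\cF_s$, then $\kappa(\cF)\le\sum_i\kappa(\cF_i)$. In particular, $\kappa(S,S')$ is monotone and subadditive in each argument.
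  \item[(K2)] If each path in $\cF$ meets $S$, then $\kappa(\cF)\le|S|$. Also, $\kappa(S,S')\ge|S\cap S'|$.
  \item[(K3)] The probability that no path in $\cF$ is closed is also $2^{-\kappa(\cF)}$.
\end{itemize}

Strength can be shared out by a moving-knife argument.
A version for a single family appears in \cite{GHZ25}.

\begin{lemma}\label{lem:divide}
Let $\cF_{i,j}$, for $i\in[m]$ and $j\in[s]$, be families of strength at most $1$, and write $\cF_{i,J}:=\bigcup_{j\in J}\cF_{i,j}$.
Let $t\ge1$, and suppose that $\kappa(\cF_{i,[s]})\ge m(t+1)$ for all $i$.
Then there are pairwise disjoint intervals $J_1,\dots,J_m\subseteq[s]$ with $\kappa(\cF_{i,J_i})\ge t$ for all $i$.
\end{lemma}

\begin{proof}
Let $J$ be the shortest initial interval such that $\kappa(\cF_{i,J})\ge t$ for some $i$, and put $J_i:=J$ for one such $i$.
By minimality and (K1), every index $i'$ has $\kappa(\cF_{i',J})\le t+1$.
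Hence $\kappa(\cF_{i',[s]\setminus J})\ge(m-1)(t+1)$.
Now apply induction on $m$ to the other indices and the interval $[s]\setminus J$.
\end{proof}

Next we describe the planar domains that we work in.

\begin{definition}[patch and quad]
A \emph{patch} is a connected plane graph all of whose bounded faces are triangles.
Its \emph{outer walk} is the closed walk around the outer face; a vertex may occupy several \emph{positions} on it.
A \emph{quad} is a patch whose outer walk is divided into four consecutive subwalks $L,T,R,B$, called its left, top, right, and bottom sides.
Each side ends at the position where the next begins, and a side may have length zero.
\end{definition}

Every quad $Q$ has the following properties.
\begin{itemize}
  \item[(Q1)] If positions $p_1,p_2,p_3,p_4$, not necessarily distinct, occur in this cyclic order, then every path from $p_1$ to $p_3$ meets every path from $p_2$ to $p_4$. In particular, every $L$--$R$ path meets every $T$--$B$ path.
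  \item[(Q2)] A vertex set that meets every $L$--$R$ path contains a $T$--$B$ path. The same holds with the two pairs of sides exchanged.
  \item[(Q3)] A $T$--$B$ path $\pi$ splits $Q$ into two quads $Q^-$ and $Q^+$ whose union is $Q$ and whose common vertices are those of $\pi$. The left and right sides of $Q^-$ are $L$ and $\pi$, and those of $Q^+$ are $\pi$ and $R$. Their top and bottom sides are subwalks of $T$ and $B$.
\end{itemize}
Property (Q1) follows from the Jordan curve theorem.
For the other two, surround $Q$ by a cycle of four new vertices $z_L,z_T,z_R,z_B$, and join each of them to all the positions of its side.
The result is a triangulated disc, possibly with parallel edges.
Extended to $z_T$ and $z_B$, the path $\pi$ cuts this disc in two, which gives (Q3).
Property (Q2) is the Hex theorem, with the usual proof \cite{Gal79}.
Colour $z_T$, $z_B$, and the given set black, and all other vertices white.
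Starting at $z_Lz_T$, follow the two-coloured edges from triangle to triangle until another outer edge is reached.
This traces a black walk from $z_T$ to $z_B$ or a white walk from $z_L$ to $z_R$, and the hypothesis excludes the latter.

\subsection{Joining strongly connected sets}

Put $K_0:=224$.
The next lemma joins two strongly connected sets while adding little to their strength to the outer face.

\begin{lemma}\label{lem:join}
Let $Q$ be a plane graph, and let $Z$ be a set of vertices on its outer face.
Let $S$ and $S'$ be connected sets with $\kappa(S,S')\ge K_0$.
Then there is a connected set $U\supseteq S\cup S'$ with
\[
  \kappa(U,Z)\le\kappa(S,Z)+\kappa(S',Z)+1.
\]
\end{lemma}

\begin{proof}
If $S\cup S'$ is connected, take $U=S\cup S'$.
So assume that $S$ and $S'$ are disjoint and not adjacent.
Let $H:=Q-(S\cup S')$.
A \emph{link} is a component of the subgraph of $H$ induced by the open vertices that is adjacent to both $S$ and $S'$.
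Let $N$ be the number of links.
For the topological steps, add a vertex $z$ in the outer face adjacent to all of $Z$, and contract $S$ and $S'$ to vertices $s$ and $s'$, keeping parallel edges.

We first show that $\Ex N\ge8$.
List the edges from $s$ to $H$ in their cyclic order around $s$, and let $x_j$ be the end in $H$ of the $j$th edge.
Let $\cF_j$ be the family of paths in $H$ from $x_j$ to a neighbour of $S'$.
Then $\kappa(\cF_j)\le1$ by (K2), and $\kappa(\bigcup_j\cF_j)\ge K_0=32\cdot7$ by (K1).
Lemma~\ref{lem:divide} gives $32$ disjoint intervals of edges, each carrying a family of strength at least $6$.
Number them in order.
By (K3), with probability at least $1-32\cdot2^{-6}=1/2$, each odd interval carries an open path and each even interval carries a closed path.

On this event, the $16$ open paths lie in different links.
Indeed, if two were in the same link, their edges at $s$ would lie on a cycle consisting of $s$ and open vertices of $H$.
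On each side of this cycle, an edge at $s$ leads to a closed path that ends at a neighbour of $s'$.
Thus $s'$ would lie strictly on both sides of the cycle, which is impossible.
Hence $\Ex N\ge8$.

For a set $C\subseteq V(H)$, let $C^+$ consist of $C$ and its neighbours in $H$.
Call $C$ \emph{exposed} if $H$ has a $C$--$Z$ path all of whose vertices outside $C^+$ are open.
We claim that in every configuration, at most four links are exposed.
We may assume that $N\ge5$.
For each link, choose a path from $s$ to $s'$ whose inner vertices lie in that link.
These $N$ paths divide the sphere into $N$ regions, each bounded by two cyclically consecutive paths.
Number the links $C_1,\dots,C_N$ and their paths $\pi_1,\dots,\pi_N$ cyclically, so that $z$ lies in the region between $\pi_N$ and $\pi_1$.

Suppose that a path $\xi$ exposes $C_i$, where $3\le i\le N-2$.
The cycle $\pi_1\cup\pi_N$ separates $C_i$ from $z$, so $\xi$ meets it at a vertex $y\in C_1\cup C_N$.
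The cycle $\pi_2\cup\pi_{N-1}$ separates $C_i$ from $y$.
Let $x\in C_2\cup C_{N-1}$ be the last vertex of $\xi$ on this second cycle before $y$.
The vertices of $\xi$ after $x$, up to and including $y$, lie strictly on the other side of that cycle from $C_i$.
They are therefore outside $C^+_i$, and so they are open.
But then $x$ and $y$ belong to the same link.
This contradiction proves the claim.

Now let $C$ range over the connected subsets of $H$ that are adjacent to both $S$ and $S'$.
Whether $C$ is a link depends only on the states in $C^+$, and whether it is exposed depends only on the states outside $C^+$.
Consequently,
\[
  \sum_C\Pr(C\text{ is a link})\Pr(C\text{ is exposed})\le4,
  \qquad\text{while}\qquad
  \sum_C\Pr(C\text{ is a link})=\Ex N\ge8.
\]
So some fixed set $C$ is exposed with probability at most $1/2$.
An open $C$--$Z$ path in $H$ exposes $C$, so the family of $C$--$Z$ paths in $H$ has strength at most $1$.
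Take $U:=S\cup C\cup S'$.
Every $U$--$Z$ path either meets $S\cup S'$ or belongs to that family, and (K1) finishes the proof.
\end{proof}

\subsection{Packing weakly connected sets}

We turn to sets that are too weakly connected to each other for Lemma~\ref{lem:join} to be of use.

\begin{lemma}\label{lem:packing}
For every integer $K\ge1$, there are positive integers $m$ and $M$ with the following property.
No quad with $\kappa(L,R)\le K$ contains pairwise disjoint connected sets $S_1,\dots,S_m$ such that
\[
  \kappa(S_i,L)\ge M,\qquad\kappa(S_i,R)\ge M,\qquad\kappa(S_i,S_j)\le K_0
  \qquad\text{for all $i\ne j$.}
\]
\end{lemma}

\begin{proof}
Put $k:=2^{K+K_0+1}$ and $m:=4k$.
Choose an integer $t$ with $2m\cdot2^{-t}\le2^{-K_0-1}$, and put $M:=m(K_0+t+1)$.
Suppose that the sets exist.
We will find too many disjoint closed $L$--$R$ paths.

An \emph{arm} of $S_i$ is a path that starts in $S_i$ and avoids every $S_j$ with $j\ne i$.
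An $S_i$--$L$ path that is not an arm contains an $S_i$--$S_j$ path for some $j\ne i$.
By (K1), the arms of $S_i$ that end in $L$ have strength at least $M-mK_0=m(t+1)$, and so do those that end in $R$.
Apply Lemma~\ref{lem:divide}, taking for $\cF_{i,j}$ the arms of $S_i$ that end at the vertex in the $j$th position of $L$.
After renumbering the sets, we obtain intervals $J_1<\dots<J_m$ of positions on $L$ such that the arms from $S_i$ to $J_i$ have strength at least $t$.

Let $\mathcal A$ be the event that each $S_i$ has an arm to $J_i$ and an arm to $R$, both open if $i$ is odd and both closed if $i$ is even.
By (K3) and a union bound,
\begin{equation}\label{eq:arms}
  \Pr(\mathcal A)\ge1-2m\cdot2^{-t}\ge1-2^{-K_0-1}.
\end{equation}

Fix a configuration in $\mathcal A$, and let $H_i$ be the union of $S_i$ and two such arms.
It is connected and contains a path from $J_i$ to $R$.
By (Q1), for $a<b<c$, every path from $J_a$ to $J_c$ meets $H_b$.
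If $i$ and $j$ have different parities, then $H_i$ and $H_j$ are disjoint by construction.
If $a<c$ have the same parity, then $H_a$ and $H_c$ are disjoint too, since otherwise their union would contain a path from $J_a$ to $J_c$ avoiding $H_{a+1}$.
So the $H_i$ are pairwise disjoint, and it follows that
\begin{equation}\label{eq:ordered}
  \text{every $H_a$--$H_c$ path meets $H_b$ whenever $a<b<c$.}
\end{equation}

Let $\mathcal J:=\{1,5,9,\dots,4k-3\}$.
For $a\in\mathcal J$, an \emph{$a$-rung} is an $H_a$--$H_{a+2}$ path with no inner vertex in $H_a\cup H_{a+2}$.
By \eqref{eq:ordered}, an $a$-rung cannot meet $H_b$ for $b>a+2$, as it would have to pass through $H_{a+2}$ first.
Symmetrically, it cannot meet $H_b$ for $b<a$.
So for $a<c$ in $\mathcal J$, an $a$-rung and a $c$-rung both avoid $H_{a+3}$.
They are disjoint, since otherwise their union would contain an $H_a$--$H_c$ path violating \eqref{eq:ordered}.

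Call $a\in\mathcal J$ \emph{good} if there is no open $S_a$--$S_{a+2}$ path.
The chosen arms of $S_a$ and $S_{a+2}$ are open, so for good $a$, every $a$-rung has a closed vertex.
Every $T$--$B$ path meets both $H_a$ and $H_{a+2}$ by (Q1), and thus contains an $a$-rung.
By (Q2), the set of closed vertices that lie on $a$-rungs contains an $L$--$R$ path.
The paths obtained from different good indices are disjoint.

Let $N$ be the maximum number of pairwise disjoint closed $L$--$R$ paths.
We have shown that on $\mathcal A$, it is at least the number of good indices.
Each $a\in\mathcal J$ is good with probability at least $2^{-K_0}$.
With \eqref{eq:arms}, this gives
\[
  \Ex N\ge k\,(2^{-K_0}-2^{-K_0-1})=2^K.
\]
On the other hand, the van den Berg--Kesten inequality \cite{BK85} and (K3) give
\[
  \Pr(N\ge j)\le\Pr(N\ge1)^j\le(1-2^{-K})^j.
\]
Summing over $j\ge1$ yields $\Ex N\le2^K-1$, a contradiction.
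\end{proof}

\subsection{Cutting a quad}

Together, the last two lemmas produce a deterministic path across a quad.

\begin{proposition}\label{prop:midline}
For every integer $K\ge1$, there is an integer $F(K)\ge1$ such that every quad with $\kappa(L,R)\le K$ has a $T$--$B$ path $\pi$ with $\kappa(\pi,L\cup R)\le F(K)$.
\end{proposition}

\begin{proof}
Take $m$ and $M$ from Lemma~\ref{lem:packing}, and put $F(K):=2m(8M+9)$.
Write $\psi(S):=\kappa(S,L\cup R)$.
Each of $L$ and $R$ contains a $T$--$B$ path.
By (K2), we may therefore assume that each has at least $M$ distinct vertices.

Call a connected set $S$ with $\psi(S)\le2M+2$ a \emph{left set} if $\kappa(S,L)\ge M$, and a \emph{right set} if $\kappa(S,R)\ge M$.
Every vertex $v$ lies in a left set or a right set.
To see this, grow a connected set from $\{v\}$ one vertex at a time, and stop as soon as $\kappa(S,L)$ or $\kappa(S,R)$ is at least $M$.
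This eventually happens by (K2).
Each step increases either quantity by at most $1$, so both are then at most $M+1$.
Moreover, every vertex of $L$ lies in a left set, because by (K2) any connected subset of $L$ with $M$ vertices is one.
Likewise, every vertex of $R$ lies in a right set.

A \emph{bridge} is a connected set $S$ with
\[
  \kappa(S,L)\ge M,\qquad\kappa(S,R)\ge M,\qquad\psi(S)\le4M+4.
\]
On any $L$--$R$ path, consider the first vertex that lies in a right set.
Either this vertex or its predecessor lies in a left set, and the union of the two sets is a bridge.
So the union of all bridges meets every $L$--$R$ path.
By (Q2), it contains a $T$--$B$ path $v_1,\dots,v_q$.

Choose a maximal family $S_1,\dots,S_r$ of pairwise disjoint bridges with $\kappa(S_i,S_j)\le K_0$ for $i\ne j$.
Lemma~\ref{lem:packing} gives $r<m$.
By maximality, every bridge $S$ either meets some $S_i$ or has $\kappa(S,S_i)>K_0$ for some $i$.
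We take the union in the first case, and apply Lemma~\ref{lem:join} with $Z=L\cup R$ in the second.
Thus, for each $j\in[q]$, there are an index $i(j)\in[r]$ and a connected set $U_j$ such that
\[
  \{v_j\}\cup S_{i(j)}\subseteq U_j
  \qquad\text{and}\qquad
  \psi(U_j)\le8M+9.
\]

Set $a_1:=1$.
Given $a_h$, let $b_h$ be the largest index with $i(b_h)=i(a_h)$.
Stop if $b_h=q$, and otherwise set $a_{h+1}:=b_h+1$.
The labels $i(a_h)$ are distinct, so there are at most $r$ rounds.
The sets $U_{a_h}$ and $U_{b_h}$ intersect, and $v_{b_h}$ is adjacent to $v_{a_{h+1}}$.
Hence $\bigcup_h(U_{a_h}\cup U_{b_h})$ is connected, and it contains a path $\pi$ from $v_1$ to $v_q$.
By subadditivity, $\psi(\pi)\le2r(8M+9)\le F(K)$.
\end{proof}

By repeated halving, the path can be given bounded strength to almost all vertices at once.
For a quad $Q$, write $Q^\circ:=V(Q)\setminus(L\cup R)$.
Put $F_0:=F$ and $F_{j+1}(K):=F_j(F(K))$.

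\begin{corollary}\label{cor:thin}
Let $K\ge1$ and $j\ge0$ be integers.
Every quad $Q$ with $\kappa(L,R)\le K$ has a $T$--$B$ path $\pi$ and a set $Y\subseteq Q^\circ$ such that
\[
  |Y|\le2^{-j}|Q^\circ|
  \qquad\text{and}\qquad
  \kappa_Q(\pi,V(Q)\setminus Y)\le F_j(K).
\]
\end{corollary}

\begin{proof}
The case $j=0$ is Proposition~\ref{prop:midline}, with $Y=Q^\circ$.
To pass from $j$ to $j+1$, use (Q3) to split $Q$ along the path $\pi_0$ given by that proposition.
In each of $Q^-$ and $Q^+$, the strength between the left and right sides is at most $F(K)$.
The sets $(Q^-)^\circ$ and $(Q^+)^\circ$ are disjoint subsets of $Q^\circ$, so by symmetry we may assume that $|(Q^-)^\circ|\le|Q^\circ|/2$.

Apply the induction hypothesis to $Q^-$ to get $\pi$ and $Y$.
Every edge of $Q$ with an end in $Y$ belongs to $Q^-$, because $Y$ avoids $\pi_0$.
Hence a path in $Q$ from $\pi$ to $V(Q)\setminus Y$, stopped at its first vertex outside $Y$, is a path in $Q^-$.
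By (K1),
\[
  \kappa_Q(\pi,V(Q)\setminus Y)\le\kappa_{Q^-}(\pi,V(Q^-)\setminus Y)\le F_j(F(K)).\qedhere
\]
\end{proof}

If we only want to reach three sides, then no hypothesis on the strength is needed.
Put $C_0:=2F_7(2)$.

\begin{corollary}\label{cor:tripod}
Let $Q$ be a patch whose outer walk is divided into three consecutive subwalks $I_1,I_2,I_3$, possibly of length zero, each ending where the next begins.
Then there are a connected set $W$ that meets all three of them and a set $Y\supseteq W$ such that
\[
  |Y|\le\frac{|V(Q)|}{64}+C_0
  \qquad\text{and}\qquad
  \kappa_Q(W,V(Q)\setminus Y)\le C_0.
\]
\end{corollary}

\begin{proof}
Write $I_3=(x_1,\dots,x_s)$.
For $j\in[s]$, we can make $Q$ a quad with
\[
  L=I_1,\qquad T=I_2,\qquad R=(x_1,\dots,x_j),\qquad B=(x_j,\dots,x_s).
\]
Take the least $j$ for which $\kappa(L,R)\ge1$.
It exists by (K2), since $x_s\in L$.
By minimality, (K1), and (K2), we have $\kappa(L,R)\le2$.
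By (K3), a closed $L$--$R$ path exists with probability at least $1/2$.
Such a path meets every $T$--$B$ path, so $\kappa(T,B)\le1$.

We may therefore apply Corollary~\ref{cor:thin} in both directions, with $K=2$ and seven halvings.
We get a $T$--$B$ path and an $L$--$R$ path, together with sets $Y'$ and $Y''$ of size at most $|V(Q)|/128$ each.
Let $W$ be the union of the two paths.
It meets all the sides, and it is connected by (Q1).
By (K1), $\kappa(W,V(Q)\setminus(Y'\cup Y''))\le C_0$.
By (K2), at most $C_0$ vertices of $W$ lie outside $Y'\cup Y''$.
So we can take $Y:=Y'\cup Y''\cup W$.
\end{proof}

\subsection{The separator}

\begin{proof}[Proof of Theorem~\ref{thm:separator}]
We take $n_0:=64C_0$ and $c:=2^{-4C_0}$.
Adding edges only strengthens the conclusion, so we may assume that $G=(V,E)$ is a triangulation of the sphere.

For disjoint sets $W$ and $D$, say that $W$ is \emph{thin for $D$} if there is a set $Y\supseteq W$ with
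\begin{equation}\label{eq:thin}
  |Y|\le n/32
  \qquad\text{and}\qquad
  \kappa_{G[D\cup W]}(W,D\setminus Y)\le C_0.
\end{equation}
In that case, $W$ is thin for every subset of $D$.
An \emph{enclosure} is a list $D,W_1,\dots,W_r$ of pairwise disjoint, pairwise adjacent, connected sets such that
\begin{itemize}
  \item $|D|>n/2$ and $r\ge1$;
  \item every vertex outside $D$ with a neighbour in $D$ belongs to some $W_i$;
  \item each $W_i$ is thin for $D$.
\end{itemize}
Since $G$ has no $K_5$ minor, every enclosure has $r\le3$.
Enclosures exist: a triangulation is $2$-connected, so we can take $W_1=\{v\}$ and $D=V\setminus\{v\}$.
Choose one with $|D|$ minimum.

We first check that Corollary~\ref{cor:tripod} applies to $G[D]$.
The set $V\setminus D$ is connected, because each of its components meets the connected set $\bigcup_iW_i$.
So it lies in one face of $G[D]$, which we regard as the outer face.
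All other faces of $G[D]$ are faces of $G$, and hence $G[D]$ is a patch.

List the edges from $D$ to $V\setminus D$ in their cyclic order along the outer walk, and label an edge $i$ if its outer end is in $W_i$.
The edges with a given label $i$ are cyclically consecutive.
Otherwise, after contracting $D$ and $W_i$, two of them would form a cycle with edges of other labels on both sides.
This is impossible, because $\bigcup_{j\ne i}W_j$ is connected.
As all faces of $G$ are triangles, at least one listed edge leaves from each position of the outer walk.
For the same reason, two consecutive edges either leave from the same position or have the same outer end.
So the outer walk divides into $r$ consecutive subwalks, each ending where the next begins, such that every vertex of the $i$th has a neighbour in $W_i$.
If $r<3$, we add subwalks of length zero.

Corollary~\ref{cor:tripod} now gives a connected set $W_{r+1}\subseteq D$ adjacent to all of $W_1,\dots,W_r$.
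Since $n/64+C_0\le n/32$, it is thin for $D\setminus W_{r+1}$.
Suppose that a component $D'$ of $G[D\setminus W_{r+1}]$ had more than $n/2$ vertices.
Then $D'$, together with those of $W_1,\dots,W_{r+1}$ that are adjacent to it, would be an enclosure with $|D'|<|D|$.
Thus all these components have at most $n/2$ vertices.

The components contain more than $n/2-n/32$ vertices in total, so some union $U$ of them has $n/4\le|U|\le n/2$.
Indeed, we take one component of size at least $n/4$ if there is one, and otherwise add components until the total reaches $n/4$.
Each of $W_1,\dots,W_{r+1}$ is thin for $U$.
Let $Y_1,\dots,Y_{r+1}$ be the corresponding sets in \eqref{eq:thin}, and let $Y^*$ be their union, so that $|Y^*|\le n/8$.
Define
\[
  V_1:=V\setminus(U\cup Y^*)
  \qquad\text{and}\qquad
  V_2:=U\setminus Y^*.
\]
These sets are disjoint, and $|V_1|\ge3n/8$ and $|V_2|\ge n/8$.

By (K1), with probability at least $2^{-4C_0}=c$, there is no $i\le r+1$ for which $G[U\cup W_i]$ has an open path from $W_i$ to $U\setminus Y_i$.
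Suppose that this event occurs, and that an open path joins a neighbour of some $u\in V_1$ to $V_2$.
Put $u$ in front of this path, and let $x$ be the last vertex of the resulting walk that lies outside $U$.
Then $x$ has a neighbour in $U$, so $x\in W_i$ for some $i\le r+1$.
As $W_i\subseteq Y^*$, we have $x\ne u$.
The part of the walk from $x$ onwards is therefore an open path in $G[U\cup W_i]$ from $W_i$ to $U\setminus Y_i$.
This is a contradiction.
\end{proof}

\begin{remark}
The sets $V_1$ and $V_2$ appear only in the analysis, so the algorithm never has to find them.
The proof gives $F(K)=2^{O(K)}$, and $C_0$ comes from iterating $F$ eight times.
This is why the exponent in Theorem~\ref{thm:gap} is so large.
\end{remark}

\section{Optimal spectral gap on sparse graphs}\label{sec:sparse}

In this section we prove Theorem~\ref{thm:sparse}.
The argument does not use percolation.

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
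Put $p:=\lambda/(1+\lambda)$ and $\theta:=\sqrt{8dp}<1$.
Fix a function $f$, and let $g_v:=f-P_vf$.
If $u$ and $v$ are distinct and nonadjacent, then $P_u$ and $P_v$ commute, so
\[
  \langle g_u,g_v\rangle=\|(I-P_u)(I-P_v)f\|^2\ge0.
\]
Summing over ordered pairs, define
\[
  a:=\mathcal E(f)+\sum_{u\ne v,\ uv\notin E}\langle g_u,g_v\rangle
  \qquad\text{and}\qquad
  b:=\sum_{u,v:\ uv\in E}|\langle g_u,g_v\rangle|.
\]
Then $a\ge\mathcal E(f)$ and $a+b=\sum_{u,v}|\langle g_u,g_v\rangle|$.
We will show that $b\le\theta a$.

Let $s_{uv}\in\{-1,1\}$ be the sign of $\langle g_u,g_v\rangle$, and put $w_v:=\sum_{u:\,u\to v}s_{uv}g_u$.
Then $b=2\sum_v\langle g_v,w_v\rangle$.
Any two vertices, equal or not, have at most $d$ common out-neighbours.
Expanding the squares therefore gives
\begin{equation}\label{eq:in-stars}
  \sum_v\|w_v\|^2\le d(a+b).
\end{equation}

When $X_v=1$, every neighbour $u$ of $v$ is forced to have spin $0$, and so $g_u=0$.
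Thus $w_v$ vanishes on $\{X_v=1\}$.
Next, condition on all spins other than $X_v$.
If a neighbour of $v$ has spin $1$, then $g_v=0$.
Otherwise $X_v$ is Bernoulli with mean $p$, and $g_v$ is a multiple of $X_v-p$.
The event $X_v=0$ contributes $p^2(1-p)$ to the variance $p(1-p)$.
It follows that $\|g_v\mathbf 1_{\{X_v=0\}}\|^2=p\|g_v\|^2$.
By Cauchy--Schwarz and \eqref{eq:in-stars},
\[
  b^2\le4p\,\mathcal E(f)\sum_v\|w_v\|^2\le\frac{\theta^2}2\,a(a+b).
\]
If $b>a$, this gives $b^2\le\theta^2b^2$ with $b>0$, which is false.
So $b\le a$, and the same inequality then gives $b\le\theta a$.
Consequently,
\[
  \Big\|\sum_vg_v\Big\|^2\ge a-b\ge(1-\theta)\,\mathcal E(f).
\]

The chain is irreducible, so $\gap(P)>0$.
Take $f$ to be a unit eigenfunction of $P$ with eigenvalue $1-\gap(P)$.
Since $\sum_vg_v=n(I-P)f$, the left-hand side above equals $n^2\gap(P)^2$, while $\mathcal E(f)=n\gap(P)$.
Dividing gives $n\gap(P)\ge1-\theta$.
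\end{proof}

\end{document}
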